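\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{define}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dm}{\diamond}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title[Inviscid magnetohydrodynamics system]{Emergence of viscosity in the two-dimensional inviscid magnetohydrodynamics system forced by space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional magnetohydrodynamics system whose magnetic potential is forced by space-time white noise. This system is critical, so that regularity structures and paracontrolled distributions do not apply. We do not weaken the nonlinear terms, and we allow the viscosity to vanish, in which case the momentum equation has neither dissipation nor noise. We prove that the approximation with frequency cutoff $N$ acquires a viscosity asymptotic to $\log N/(16\pi\eta)$, where $\eta$ is the resistivity, while the resistivity is not renormalized. In equilibrium, the time-rescaled velocity converges to the stochastic Stokes equation. Far from equilibrium, the rescaled inviscid resistive system converges to the deterministic viscous non-resistive system, and in particular to the Navier-Stokes equations if there is no macroscopic magnetic field. The results persist under a Hall term acting at the cutoff scale. The proof rests on one estimate, which trades a velocity mode for a pair of magnetic modes of higher frequency.
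\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation from physics}

At positive temperature every dissipative mechanism comes with a noise. Viscosity is accompanied by the random stress of Landau and Lifshitz, and resistivity by a random electric field. For a planar conducting fluid on $\T^2=(\mathbb R/2\pi\mathbb Z)^2$ at unit temperature, this gives the magnetohydrodynamics (MHD) system
\begin{subequations}\label{MHD}
\begin{align}
\partial_t u+(u\cdot\nabla)u+\nabla\pi&=\nu\Delta u+(b\cdot\nabla)b+\sqrt{2\nu}\,\nabla^\perp\xi_1,&\nabla\cdot u&=0,\\
\partial_t b+(u\cdot\nabla)b&=\eta\Delta b+(b\cdot\nabla)u+\sqrt{2\eta}\,\nabla^\perp\xi_2,&\nabla\cdot b&=0.
\end{align}
\end{subequations}
Here $\nabla^\perp=(-\partial_2,\partial_1)$, and $\xi_1,\xi_2$ are independent scalar space-time white noises (STWN). If $b=\nabla^\perp\psi$, the second equation reads $\partial_t\psi+u\cdot\nabla\psi=\eta\Delta\psi+\sqrt{2\eta}\,\xi_2$. We assume throughout that
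\[
\nu\ge0,\qquad\eta>0 .
\]
The case of greatest interest is $\nu=0$. The fluid is then ideal, and feels the noise only through the Lorentz force.

The basic physical question is which viscosity and resistivity are seen at large scales. For the planar Navier-Stokes (NS) equations, Forster, Nelson and Stephen \cite{FNS77} predicted a viscosity growing like the square root of the logarithm of the scale. Camargo and Tasso \cite{CT92} applied the renormalization group to the effective coefficients of the randomly forced MHD system. The closure computation of Pouquet \cite{P78} indicates that in the plane, kinetic and magnetic fluctuations contribute to the effective resistivity with opposite signs. For \eqref{MHD}, a formal one-loop computation gives
\begin{equation}\label{flow}
\frac{d\nu_{\rm eff}}{dl}=\frac1{16\pi}\Big(\frac1{\nu_{\rm eff}}+\frac1{\eta_{\rm eff}}\Big),\qquad\frac{d\eta_{\rm eff}}{dl}=0,
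\end{equation}
where $l$ is the logarithm of the scale. Without the magnetic term one finds $\nu_{\rm eff}\sim\sqrt{l/8\pi}$. With it one finds $\nu_{\rm eff}\sim l/(16\pi\eta)$. Our aim is to prove the second law, in and out of equilibrium. We never use \eqref{flow}, which has no small parameter at the first scales and is singular there if $\nu=0$.

\subsection{Relevant mathematical results}

If the STWN acts on $u$ and $b$ themselves, which is one derivative smoother than in \eqref{MHD}, the equations are locally subcritical in dimensions two and three, in the sense of \cite{H14}; see also \cite{GIP15}. Global solutions in the plane are due to Da Prato and Debussche \cite{DD02} and Hairer and Rosati \cite{HR24} for the NS equations, and to Yamazaki \cite{Y23} for the MHD system. In dimension three, Yamazaki \cite{Y19,Y20}, following Zhu and Zhu \cite{ZZ17}, constructed local solutions of the MHD system. He proved that its discretizations converge to them up to the explosion time, once 32 first-order drift terms are added. The paper \cite{Y20} is our starting point. It names two obstacles: the absence of viscosity in the planar MHD system, and the loss of subcriticality, as caused for instance by the Hall term.

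The system \eqref{MHD} is invariant under diffusive scaling, hence critical. The corresponding NS equations have been studied by Cannizzaro and Kiedrowski \cite{CK24}, Jin and Perkowski \cite{JP24}, and Kotitsas, Romito, Yang and Zhu \cite{KRYZ25}. These works concern the weak coupling regime, in which the planar nonlinearity is divided by $\sqrt{\log N}$. At fixed coupling, logarithmic bounds on transport coefficients were obtained in \cite{Y04,LRY05,CET23}. Cannizzaro, Moulard and Toninelli \cite{CMT25} proved a Gaussian scaling limit at fixed coupling for the planar stochastic Burgers equation, with diffusivity of order $(\log t)^{2/3}$; see \cite{CKM26,M26} for further models in that class. Out of equilibrium, the NS equations were derived from three-dimensional stochastic lattice gases by Esposito, Marra and Yau \cite{EMY96} and by Quastel and Yau \cite{QY98}.

In all of these works, the noise and the microscopic dissipation act directly on the field whose transport coefficient is sought. Flandoli, Galeati and Luo \cite{FGL21} obtained the NS equations from the Euler equations by inserting a prescribed transport noise, whose It\^o-Stratonovich corrector becomes the viscosity. We are not aware of an earlier scaling limit for \eqref{MHD}, or for a critical equation in which the noise misses one of the conserved fields entirely.

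\subsection{Statement of main results}

\begin{define}
Let $\Lambda=\{k\in\mathbb Z^2:0<|k|\le N\}$ and $e_k(x)=ik^\perp e^{ik\cdot x}/(2\pi|k|)$. Let $\Pi_N$ be the orthogonal projection onto the span of $\{e_k\}_{k\in\Lambda}$. The approximation $y^N=(u^N,b^N)$ of \eqref{MHD} is the solution in the range of $\Pi_N$ of
\begin{equation}\label{approx}
\begin{aligned}
du&=[\nu\Delta u-\Pi_N((u\cdot\nabla)u-(b\cdot\nabla)b)]\,dt+\sqrt{2\nu}\,\Pi_N\nabla^\perp dW_1,\\
db&=[\eta\Delta b-\Pi_N((u\cdot\nabla)b-(b\cdot\nabla)u)]\,dt+\sqrt{2\eta}\,\Pi_N\nabla^\perp dW_2,
\end{aligned}
\end{equation}
where $W_1,W_2$ are independent cylindrical Wiener processes on $L^2(\T^2)$. We write $\mu$ for the standard Gaussian measure on the real Hilbert space of such pairs $(u,b)$, and $\mu^w$ for its translate by $w$. Finally,
\[
\ell=\log N,\qquad\nu_*=\frac1{16\pi\eta}.
\]
\end{define}

The nonlinear terms in \eqref{approx} preserve the energy and the Lebesgue measure. Hence $y^N$ is global and $\mu$ is invariant.

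\begin{theorem}\label{thm1}
Let $\nu\ge0$, $\eta>0$, and let $y^N(0)$ have law $\mu$. Fix $T>0$ and $M\ge1$.
\begin{enumerate}
\item As $N\to\infty$, the process $t\mapsto\Pi_My^N(t/\ell)$ converges in law in $C([0,T];L^2)$ to $t\mapsto(\Pi_Mv(t),\Pi_M\zeta)$. Here $v$ is the stationary mean-zero solution of
\[
\partial_tv=\nu_*\Delta v+\sqrt{2\nu_*}\,\nabla^\perp\xi,
\]
$\xi$ is an STWN, and $\zeta$ is an independent divergence-free spatial white noise.
\item Let $dz=\eta\Delta z\,dt+\sqrt{2\eta}\,\Pi_N\nabla^\perp dW_2$ with $z(0)=b^N(0)$. Then
\[
\E\sup_{t\le T}\|\Pi_M(b^N-z)(t)\|_{L^2}^2+\E\sup_{t\le T}\Big\|\int_0^t\Pi_Mu^N(s)\,ds\Big\|_{L^2}^2\le\frac{C(\nu,\eta,T,M)}{\log N}.
\]
\end{enumerate}
\end{theorem}

Thus the effective viscosity is $\nu_*\log N$ and the effective resistivity is $\eta$. Such a viscosity balances the nonlinear terms when the fields have size $\log N$. The next theorem treats data of that size. We write $H(\cdot\,|\,\cdot)$ for relative entropy.

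\begin{theorem}\label{thm2}
Let $\nu\ge0$, $\eta>0$. Let $\bar y=(v,B)\in C([0,T];H^3(\T^2))$ be a mean-zero, divergence-free solution of the viscous non-resistive MHD system
\begin{equation}\label{limit}
\partial_tv+(v\cdot\nabla)v+\nabla\pi=\nu_*\Delta v+(B\cdot\nabla)B,\qquad\partial_tB+(v\cdot\nabla)B=(B\cdot\nabla)v.
\end{equation}
Let $y^N(0)$ have law $\mu^{\ell\Pi_N\bar y(0)}$. Then
\begin{equation}\label{entropyconv}
\lim_{N\to\infty}\ \sup_{t\le T}\ \ell^{-2}H\big(\mathrm{Law}(y^N(t/\ell))\,\big|\,\mu^{\ell\Pi_N\bar y(t)}\big)=0,
\end{equation}
and for every $\sigma>1$,
\[
\lim_{N\to\infty}\ \sup_{t\le T}\ \E\big\|\ell^{-1}y^N(t/\ell)-\bar y(t)\big\|_{H^{-\sigma}}^2=0 .
\]
\end{theorem}

If $B(0)=0$ and $v(0)\in H^3$, then \eqref{limit} reduces to the planar NS equations and $T$ is arbitrary.

\begin{remark}
The process $\ell^{-1}y^N(t/\ell)$ solves \eqref{approx} with viscosity $\nu/\ell$, resistivity $\eta/\ell$ and noise of amplitude $O(\ell^{-3/2})$. It is therefore a formally consistent approximation of the ideal deterministic MHD system, or of the Euler equations if $B(0)=0$. By Theorem \ref{thm2} it converges to a viscous system instead. The corrections in \cite{Y20} are of first order; here the correction $\nu_*\Delta v$ is of second order and changes the type of the equation.
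\end{remark}

For the Hall-MHD system, let $u,b$ be $\mathbb R^3$-valued fields on $\T^2$. Let $\Pi_N$ project onto the divergence-free fields with Fourier support in $\Lambda$, and let $\mu$ again be the standard Gaussian measure. In \eqref{approx}, replace $\nabla^\perp dW_i$ by $(-\Delta)^{1/2}dW_i$ with $\mathbb R^3$-valued $W_i$, and add $-\iota_N\Pi_N\nabla\times((\nabla\times b)\times b)\,dt$ to the second equation.

\begin{theorem}\label{thm3}
Suppose that $\sup_NN|\iota_N|<\infty$. Then for this system Theorem \ref{thm1} holds for the horizontal components, and Theorem \ref{thm2} holds with $\bar y$ extended by zero vertical components.
\end{theorem}

The choice $\iota_N=\iota/N$ arises when a fixed Hall-MHD system with cutoff one, on a torus of side $2\pi N$, is rescaled to $\T^2$.

\begin{remark}
Let us describe the proof. The magnetic stress would produce exactly the viscosity $\nu_*\log N$ if $b$ were not transported by $u$. The transport of $b$ and the Reynolds stress are a priori of the same order, and for $\nu=0$ the usual bound on the latter is infinite. However, each of these errors contains a velocity factor. Proposition \ref{screen} replaces that factor by a pair of magnetic modes. This gains the number of dyadic scales between the factor and the cutoff, and it leaves only terms that the resistivity controls.

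Several ideas are borrowed. The decomposition of a current into a gradient, a time derivative and a small remainder follows \cite{LY97,EMY96}, and the relative entropy method is that of \cite{Y91}. Correctors built from pairs of much higher frequency appear in \cite{Y04,CMT25}. Transferring dissipation through an antisymmetric coupling is the principle of hypocoercivity \cite{DMS15}.
\end{remark}

\begin{remark}
We rely on the invariance of $\mu$, and hence on truncating the nonlinear terms. We prove nothing about dimension three, about a Hall parameter independent of $N$, or about the regularity of the deterministic inviscid system.
\end{remark}

Section \ref{sec2} contains the proofs. Standard tools, explicit computations and a table of notations are in the Appendix.

\section{Proofs of Theorems \ref{thm1}--\ref{thm3}}\label{sec2}

Throughout, $N$ is large. Constants in $\lesssim$ may depend on $\nu,\eta,T,\bar y$ and on a bound $n$ for the degrees of the polynomials involved, but not on $N$. All wave vectors range over $\Lambda$. We drop the superscript $N$.

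\subsection{The generator}

Write $u=\sum u_ke_k$ and $b=\sum b_ke_k$. A \emph{mode} is a pair $a=(k_a,\sigma_a)\in\Lambda\times\{u,b\}$. Its coordinate is $y_a$, its \emph{frequency} is $|k_a|$, and $\partial_a=\partial/\partial y_a$. By Subsection \ref{details}, the nonlinear terms of \eqref{approx} have coordinates
\begin{equation}\label{J}
J_{p,u}=\sum_{k+k'=p}\alpha(p;k,k')(u_ku_{k'}-b_kb_{k'}),\qquad J_{p,b}=\sum_{q+j=p}\beta(p;q,j)u_qb_j,
\end{equation}
where $\alpha,\beta$ are real, $\alpha$ is symmetric in $k,k'$, and
\begin{equation}\label{vertex}
|\alpha(p;k,k')|\le|p|,\qquad|\beta(p;q,j)|\le|p|\min\Big\{1,\frac{|p|}{|q|},\frac{|p|}{|j|}\Big\}.
\end{equation}
The additional decay of $\beta$ reflects the transport structure of the equation for $\psi$. We abbreviate \eqref{J} as $J_a=\sum_{c,d}V(a;c,d)y_cy_d$. The coefficient $V$ is symmetric in $c,d$, vanishes unless $k_a=k_c+k_d$, and satisfies $|V|\lesssim|k_a|$.

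Let $\|\cdot\|$ be the norm of the complex space $L^2(\mu)$, and let $\dm$ be the Wick product. The adjoint of $\partial_a$ is $y_a\dm$. A \emph{monomial} always means a Wick monomial $y_{a_1}\dm\dots\dm y_{a_n}$, and its \emph{total wave vector} is $\sum_ik_{a_i}$. The frequencies of a polynomial are those of the factors of its monomials. Distinct monomials are orthogonal, and
\begin{equation}\label{array}
\Big\|\sum x(a_1,\dots,a_n)\,y_{a_1}\dm\dots\dm y_{a_n}\Big\|^2\le n!\sum|x(a_1,\dots,a_n)|^2,
\end{equation}
with equality if the array $x$ is symmetric.

Let $S_u$ multiply a monomial by the sum of the squared frequencies of its $u$-factors. Define $S_b$ likewise, and set $S=S_u+S_b$ and
\begin{equation}\label{norms}
\|F\|_1=\|S^{1/2}F\|,\qquad\|F\|_{-1}=\|S^{-1/2}F\|,\qquad\|F\|_*=\|S_b^{-1/2}F\|.
\end{equation}
We have $\|F\|_{-1}\le\|F\|_*$, and $\|F\|_*$ is finite only if every monomial of $F$ has a $b$-factor. These operators are diagonal, so \eqref{array} holds for each of the three norms with the corresponding weight on the right. We also put
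\[
\Gamma_b(F,F')=\sum_k|k|^2\,\partial_{b_k}F\;\overline{\partial_{b_k}F'},\qquad\Gamma_b(F)=\Gamma_b(F,F),
\]
so that $\E_\mu\Gamma_b(F)=\|S_b^{1/2}F\|^2$. We define $\Gamma_u$ likewise.

The generator of \eqref{approx} is $L=-\nu S_u-\eta S_b+A$ with $A=\sum_aJ_a\partial_a$. The operator $A$ is antisymmetric, since its flow preserves $\mu$. It raises the degree by at most one, and therefore $A=A_++A_-$ with
\[
A_+F=\sum_aJ_a\dm\partial_aF,\qquad A_-F=-A_+^*F=-\sum_{a,c,d}\overline{V(a;c,d)}\,y_a\dm\partial_c\partial_dF .
\]
The operators $S_u,S_b,A_+,\partial_a$ obey the Leibniz rule for $\dm$. Hence
\begin{equation}\label{leibniz}
\begin{gathered}
L(F\dm X)=(LF)\dm X+F\dm LX+\cC(F,X),\\
\cC(F,X)=-2\sum_{a,c,d}\overline{V(a;c,d)}\,y_a\dm\partial_cF\dm\partial_dX .
\end{gathered}
\end{equation}
Let $P_R$ be the projection onto the monomials having at least one factor of frequency $\le R$.

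\begin{lemma}\label{basic}
The following bounds hold for polynomials of degree at most $n$.
\begin{enumerate}
\item Let $\chi=\sum x(k,k')b_k\dm b_{k'}$, where $x$ is symmetric and vanishes unless $|k|\le17|k'|$. Then $\|A_+\chi\|_*\lesssim\|\chi\|_1$.
\item If all frequencies of $X$ are at most $\rho\le N$, then $\|LX\|\lesssim N\rho\|X\|$.
\item If all frequencies of $g$ exceed $R$, then $\|P_RA_\pm g\|\lesssim R\sqrt\ell\,\|g\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have
\begin{equation}\label{Aplus}
A_+\chi=2\sum_{k,k'}\ \sum_{q+j=k}x(k,k')\beta(k;q,j)\,u_q\dm b_j\dm b_{k'}.
\end{equation}
The indices $(q,j,k')$ determine $k$. By \eqref{array} and \eqref{vertex},
\[
\|A_+\chi\|_*^2\lesssim\sum_{k,k'}|x(k,k')|^2\sum_j\frac{|k|^2\min\{1,|k|^2/|j|^2\}}{|j|^2+|k|^2}\lesssim\sum_{k,k'}|k|^2|x(k,k')|^2 .
\]

(2) The bound is clear for $S_u$ and $S_b$. Only modes $a$ with $|k_a|\le2\rho$ contribute to $A_\pm X$, and for these $\sum_{c,d}|V(a;c,d)|^2\lesssim N^2\rho^2$. Thus \eqref{array} gives $\|A_+X\|^2\lesssim N^2\rho^2\sum_a\|\partial_aX\|^2$. Together with the Cauchy-Schwarz inequality, it gives $\|A_-X\|^2\lesssim N^2\rho^2\sum_{c,d}\|\partial_c\partial_dX\|^2$. Both sums are $\lesssim\|X\|^2$.

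(3) In $P_RA_+g$, one of the two new factors has frequency at most $R$. Hence $\|P_RA_+g\|^2\lesssim R^2\sum_a|k_a|^2\|\partial_ag\|^2=R^2\|g\|_1^2$. In $P_RA_-g$ the new factor $y_a$ has frequency at most $R$, so
\[
\|P_RA_-g\|^2\lesssim\sum_{|k_a|\le R}\Big(\sum_c\frac{|k_a|^2}{|k_c|^2}\Big)\sum_{k_c+k_d=k_a}|k_c|^2\|\partial_c\partial_dg\|^2\lesssim R^2\ell\|g\|_1^2.\qedhere
\]
\end{proof}

\subsection{Replacing a velocity mode by a magnetic pair}

For $q\in\Lambda$ and $R>0$ set
\begin{equation}\label{G}
G_q^R=\sum_{k+k'=q,\ |k|,|k'|>R}\alpha(q;k,k')b_kb_{k'},\qquad\gamma_q^R=\|G_q^R\|_*^2 .
\end{equation}
Thus $-G_q^R$ is the part of the Lorentz force on $u_q$ exerted by frequencies above $R$. The polynomial $S_b^{-1}G_q^R$ has inner product $-\gamma_q^R$ with $J_{q,u}=A_+u_q$, and is orthogonal to every other $J_a$. Therefore
\begin{equation}\label{return}
A_-S_b^{-1}G_q^R=\gamma_q^R\,u_q .
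\end{equation}

The following proposition is the central estimate.

\begin{proposition}\label{screen}
Let $\delta\in(0,1]$. For each $q\in\Lambda$ let $|q|\le\rho_q\le N$, and let $X_q$ be a polynomial of degree at most $n$ whose frequencies are at most $\delta\rho_q$. Put
\begin{gather*}
R_q=\frac{\sqrt{N\rho_q}}{16},\qquad\chi_q=-\frac{S_b^{-1}G_q^{R_q}}{\gamma_q^{R_q}},\qquad r_q=L\chi_q+u_q,\\
g=\sum_q\chi_q\dm X_q,\qquad Z^2=\sum_q\frac{\|X_q\|^2}{|q|^2(1+\log(N/\rho_q))}.
\end{gather*}
Then $\|r_q\|_*\lesssim\|\chi_q\|_1\lesssim|q|^{-1}$, and
\begin{equation}\label{screen1}
\sum_qu_q\dm X_q=-Lg+r,\qquad\|r\|_*+\|g\|_1+\sqrt N\|g\|\lesssim Z.
\end{equation}
Moreover,
\begin{equation}\label{screen2}
\Big\|r-\sum_qr_q\dm X_q\Big\|_*\lesssim\delta Z.
\end{equation}
\end{proposition}

\begin{proof}
Write $\chi_q=\sum_{k+k'=q}x(k,k')b_kb_{k'}$ with $x$ symmetric. On the support of $x$,
\begin{equation}\label{support}
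|k|,|k'|>R_q,\qquad|q|\le\rho_q<16|k'|,\qquad|k|\le17|k'|.
\end{equation}
By Lemma \ref{lattice} (1),
\begin{equation}\label{chi}
R_q^2\|\chi_q\|^2\le\|\chi_q\|_1^2=\frac1{\gamma_q^{R_q}}\lesssim\frac1{|q|^2(1+\log(N/\rho_q))}.
\end{equation}
By \eqref{return}, $A_-\chi_q=-u_q$. Hence $r_q=-\eta S_b\chi_q+A_+\chi_q$, and Lemma \ref{basic} (1) gives $\|r_q\|_*\lesssim\|\chi_q\|_1$. By \eqref{leibniz}, the identity in \eqref{screen1} holds with
\begin{equation}\label{three}
r=\sum_qr_q\dm X_q+\sum_q\chi_q\dm LX_q+\sum_q\cC(\chi_q,X_q).
\end{equation}

The polynomials $\chi_q$ and $r_q$ have total wave vector $q$. In $g$ and in the first two sums of \eqref{three}, list their factors first. Different values of $q$ then occupy disjoint sets of indices in the array of \eqref{array}. Using \eqref{support} and \eqref{chi}, we obtain
\[
\|g\|_1^2+N\|g\|^2+\Big\|\sum_qr_q\dm X_q\Big\|_*^2\lesssim\sum_q\|\chi_q\|_1^2\|X_q\|^2\lesssim Z^2 .
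\]
Every monomial of $\chi_q\dm LX_q$ has a $b$-factor of frequency above $R_q$. By Lemma \ref{basic} (2) and the choice of $R_q$,
\[
\Big\|\sum_q\chi_q\dm LX_q\Big\|_*^2\lesssim\sum_q\frac{\|\chi_q\|^2\|LX_q\|^2}{R_q^2}\lesssim\sum_q\frac{\delta^2N^2\rho_q^2}{R_q^4}\|\chi_q\|_1^2\|X_q\|^2\lesssim\delta^2Z^2 .
\]

The last sum in \eqref{three} equals $-4\sum_{a,k'}y_a\dm b_{k'}\dm Y_{a,k'}$, where
\[
Y_{a,k'}=\sum_d\overline{V(a;(k,b),d)}\,x(k,k')\,\partial_dX_{k+k'},\qquad k=k_a-k_d .
\]
By \eqref{support}, a nonzero term has $|k_d|\le16\delta|k'|$ and $|V|\lesssim|k'|$. There are $O(\delta^2|k'|^2)$ such modes $d$. The Cauchy-Schwarz inequality yields
\begin{align*}
\Big\|\sum_q\cC(\chi_q,X_q)\Big\|_*^2&\lesssim\sum_{a,k'}\frac{\|Y_{a,k'}\|^2}{|k'|^2}\lesssim\delta^2\sum_{k,k'}|k'|^2|x(k,k')|^2\sum_d\|\partial_dX_{k+k'}\|^2\\
&\lesssim\delta^2\sum_q\|\chi_q\|_1^2\|X_q\|^2\lesssim\delta^2Z^2 .
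\end{align*}
This proves \eqref{screen1} and \eqref{screen2}.
\end{proof}

A first consequence is that, up to time derivatives, the resistivity controls everything that a positive viscosity would.

\begin{corollary}\label{hypo}
Every polynomial $F$ of degree at most $n$ with $\E_\mu F=0$ can be written as $F=-Lg+r$, where $g,r$ have degree at most $n+2$ and
\[
\|r\|_*+\|g\|_1+\sqrt N\|g\|\lesssim\|F\|_{-1}.
\]
\end{corollary}

\begin{proof}
Let $h=S^{-1}F$. Then $F=S_bh+\sum_qu_q\dm X_q$ with $X_q=|q|^2\partial_{u_q}h$. We have $\|S_bh\|_*\le\|F\|_{-1}$. Apply Proposition \ref{screen} to the sum, with $\rho_q=N$ and $\delta=1$. Here $Z=\|S_u^{1/2}h\|\le\|F\|_{-1}$.
\end{proof}

\subsection{Renormalization of the stress}

From now on $p\in\mathbb Z^2\setminus\{0\}$ is fixed, and constants may depend on it. Let
\[
K=\exp(\sqrt\ell),
\]
which grows faster than every power of $\ell$ and more slowly than every power of $N$. We split
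\begin{equation}\label{split}
J_{p,u}=J_p^{<}+D_p-G_p,\qquad G_p=G_p^{K^2},\qquad D_p=\sum_{\substack{k+k'=p\\|k|,|k'|>K^2}}\alpha(p;k,k')u_ku_{k'} .
\end{equation}
The frequencies of $J_p^<$ are at most $2K^2$, so that
\begin{equation}\label{low}
\|J_p^<\|_{-1}^2\lesssim\sum_{|k|\le2K^2}|k|^{-2}\lesssim\sqrt\ell .
\end{equation}
Define
\begin{equation}\label{phi}
\phi_p=-\eta^{-1}S_b^{-1}G_p,\qquad\lambda_p=\eta^{-1}\gamma_p^{K^2}=\nu_*|p|^2\ell+O(\sqrt\ell),
\end{equation}
where the last equality is Lemma \ref{lattice} (2). The coefficient of $b_kb_{p-k}$ in $\phi_p$ is $O(|k|^{-2})$ and vanishes for $|k|\le K^2$. Likewise $\Gamma_b(\phi_p,\phi_{p'})$ is a sum of terms $b_{p-k}\overline{b_{p'-k}}$ over $|k|>K^2$, with coefficients $O(|k|^{-2})$. Hence, for fixed $p,p'$,
\begin{equation}\label{phibounds}
\|\phi_p\|\lesssim K^{-2},\quad\|\phi_p\|_1\lesssim\sqrt\ell,\quad\big\|\eta\Gamma_b(\phi_p,\phi_{p'})-\lambda_p1_{p=p'}\big\|\lesssim K^{-2}.
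\end{equation}

\begin{proposition}\label{stress}
There are polynomials $g^{(i)},r^{(i)}$, $i=1,2$, of degree at most five, such that
\begin{equation}\label{FD}
-G_p+\lambda_pu_p=-L\phi_p-Lg^{(1)}+r^{(1)},\qquad D_p=-Lg^{(2)}+r^{(2)},
\end{equation}
and
\begin{equation}\label{FDbounds}
\|r^{(i)}\|_*+\|g^{(i)}\|_1+\sqrt N\|g^{(i)}\|\lesssim\log\ell,\qquad\|P_Kr^{(i)}\|_{-1}\lesssim\ell^2/K .
\end{equation}
\end{proposition}

\begin{proof}
We use Proposition \ref{screen} with $\delta=1$ and $\rho_q=\min\{N,2\ell|q|\}$. Summation over dyadic shells gives
\begin{equation}\label{loglog}
\sum_q\frac1{|q|^2(1+\log(N/\rho_q))}\lesssim\log\ell .
\end{equation}
We have $D_p=\sum_qu_q\dm X_q$, where $X_q$ is $\alpha(p;q,p-q)u_{p-q}$ or zero. Thus $Z^2\lesssim\log\ell$, and \eqref{screen1} provides $g^{(2)}$ and $r^{(2)}$.

Next, \eqref{return} gives $L\phi_p=G_p-\lambda_pu_p+A_+\phi_p$. Expand $A_+\phi_p$ as in \eqref{Aplus}, and write it as $F_1+F_2$, where $F_1$ collects the terms with $\min\{|q|,|j|\}\le|k|/\ell$. For each $k$ there are $O(|k|^2/\ell^2)$ such terms, with coefficients $O(|k|^{-1})$. Each has the factor $b_{p-k}$, so
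\[
\|F_1\|_*^2\lesssim\sum_k\frac{|k|^2}{\ell^2}\,\frac1{|k|^4}\lesssim\frac1\ell .
\]
The other part is $F_2=\sum_qu_q\dm X_q$, where $X_q$ is quadratic in $b$. In these terms $|k|<\ell|q|$, so the frequencies of $X_q$ are at most $\rho_q$. By \eqref{vertex},
\[
\|X_q\|^2\lesssim\sum_{|k|<\ell|q|}\frac1{|k|^2}\min\Big\{1,\frac{|k|^2}{|q|^2}\Big\}\lesssim\log\ell .
\]
By \eqref{loglog} and \eqref{screen1}, $F_2=-Lg^{(1)}+r$ with $Z\lesssim\log\ell$. Setting $r^{(1)}=F_1+r$ proves \eqref{FD} and the first bound in \eqref{FDbounds}.

By construction, $g^{(1)}$ and $g^{(2)}$ consist of monomials of degree four and three respectively, and all their frequencies exceed $K^2/\ell>K$. Since $r^{(1)}=A_+\phi_p+Lg^{(1)}$ and $r^{(2)}=D_p+Lg^{(2)}$, we get
\[
P_Kr^{(1)}=P_K(A_+\phi_p+Ag^{(1)}),\qquad P_Kr^{(2)}=P_KAg^{(2)} .
\]
By Lemma \ref{basic} (3), these have $L^2(\mu)$-norm $O(K\ell)$. The operator $A_+$ removes one factor of a monomial and $A_-$ removes two. Hence each of their monomials retains a factor of frequency above $K^2/\ell$, which gives the second bound.
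\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm1}}

Suppose that $F=-Lg+r$, with bounded degrees and $\|r\|_*+\|g\|_1+\sqrt N\|g\|\lesssim Z$. For the stationary solution and $\tau\le T$, Lemma \ref{ito} gives
\begin{equation}\label{timeint}
\E\sup_{t\le\tau}\Big|\int_0^tF(y(s))\,ds\Big|^2\lesssim(\tau+N^{-1/2})Z^2 .
\end{equation}

We start with part (2). By \eqref{J} and \eqref{vertex}, $J_{p,b}=\sum_qu_q\dm X_q$ with $X_q=\beta(p;q,p-q)b_{p-q}$ and $\|X_q\|\lesssim|q|^{-1}$. Apply Proposition \ref{screen} with $\rho_q=\min\{N,|q|+|p|\}$. Splitting the sum at $|q|=\sqrt N$ gives $Z^2\lesssim1/\ell$. The same bound holds for $u_p=u_p\dm1$, with $\rho_p=|p|$. Now use \eqref{timeint} with $\tau=T$, and integrate by parts in
\[
b_p(t)-z_p(t)=\int_0^te^{-\eta|p|^2(t-s)}J_{p,b}(y(s))\,ds .
\]
Summing over $|p|\le M$ proves (2). It also shows that $\sup_{t\le T}|b_p(t/\ell)-b_p(0)|\to0$ in probability.

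For part (1), integrate the equation of $u_p$ up to time $t/\ell$ and insert \eqref{split} and \eqref{FD}. The terms containing $\nu$ tend to zero. By \eqref{low}, Corollary \ref{hypo} and \eqref{timeint} with $\tau=T/\ell$, the contribution of $J_p^<$ has mean square $O(\ell^{-1/2})$. That of $-Lg^{(i)}+r^{(i)}$ has mean square $O((\log\ell)^2/\ell)$. Let
\[
\mathcal M_p(t)=\phi_p(y(t/\ell))-\phi_p(y(0))-\int_0^{t/\ell}L\phi_p(y(s))\,ds .
\]
Its first two terms vanish uniformly in $t$, by \eqref{phibounds} and Lemma \ref{ito}. With \eqref{phi} we conclude that
\begin{equation}\label{OU}
u_p(t/\ell)=u_p(0)-\nu_*|p|^2\int_0^tu_p(s/\ell)\,ds+\mathcal M_p(t)+o(1),
\end{equation}
uniformly on $[0,T]$ in probability.

The $\mathcal M_p$ are continuous martingales with $\overline{\mathcal M_p}=\mathcal M_{-p}$. By \eqref{phibounds},
\[
\langle\mathcal M_p,\overline{\mathcal M_{p'}}\rangle_t=\frac{2\eta}\ell\int_0^t\Gamma_b(\phi_p,\phi_{p'})(y(s/\ell))\,ds\longrightarrow2\nu_*|p|^2t\,1_{p=p'}
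\]
in $L^2$. By the martingale central limit theorem, $(\mathcal M_p)_{|p|\le M}$ converges in law to a Brownian motion with these brackets. In any joint limit with $\Pi_My(0)$ it remains a martingale in a filtration containing the initial value. By L\'evy's theorem it is independent of that value. The solution of the linear equation \eqref{OU} depends continuously on the initial value and the driving path, and (1) follows. \qed

\subsection{Estimates out of equilibrium}

We turn to the setting of Theorem \ref{thm2}. Let $f_t$ be the density of $y(t/\ell)$ with respect to $\mu$, and write $\E_tF=\int Ff_t\,d\mu$ and $H(f)=\int f\log f\,d\mu$. Define
\[
I(f)=\sup_h\int\big(2S_bh-\Gamma_b(h)\big)f\,d\mu,
\]
the supremum being over real polynomials. Optimizing over multiples of $\operatorname{Re}h$ and $\operatorname{Im}h$ gives $|\E_tS_bh|^2\le I(f_t)\,\E_t\Gamma_b(h)$ for every polynomial $h$. By Lemma \ref{entropy} (3),
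\begin{equation}\label{production}
H(f_t)+\frac\eta\ell\int_0^tI(f_s)\,ds\le H(f_0)=\frac{\ell^2}2\|\Pi_N\bar y(0)\|_{L^2}^2 .
\end{equation}
Consequently
\begin{equation}\label{CS}
\int_0^T|\E_sS_bh|\,ds\lesssim\ell^{3/2}\Big(\int_0^T\E_s\Gamma_b(h)\,ds\Big)^{1/2}.
\end{equation}

Since $\mu$ is invariant, $\|f_t\|\le\|f_0\|\le e^{C\ell^2}$. Let $m=\ell^2$ and let $m'$ be the conjugate exponent. Interpolation gives $\|f_t\|_{L^{m'}(\mu)}\le\|f_t\|^{2/m}\lesssim1$. By H\"older's inequality and Lemma \ref{hyper}, every polynomial of degree at most $n$ satisfies
\begin{equation}\label{moments}
(\E_t|F|^2)^{1/2}\lesssim\ell^n\|F\|.
\end{equation}

The first two bounds of the next lemma lose powers of $\ell$. The third removes this loss at high frequencies.

\begin{lemma}\label{noneq}
Let $\theta\in C^1([0,T])$, and consider polynomials of degree at most $n$.
\begin{enumerate}
\item $\sup_{t\le T}|\int_0^t\theta(s)\,\E_sLg\,ds|\lesssim_\theta\ell^{n+1}\|g\|$.
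\item If $\E_\mu F=0$, then $\sup_{t\le T}|\int_0^t\theta(s)\,\E_sF\,ds|\lesssim_\theta\ell^{n+3}\|F\|_{-1}$.
\item Let $R\ge K$. Let $r_i$ be polynomials with distinct total wave vectors, with $\|r_i\|_*<\infty$, and with all frequencies above $R$. Let $X_i$ be polynomials in the $u$-modes of frequency at most $R$. Set $\Theta=\sum_i\|r_i\|_*^2|X_i|^2$. Then
\[
\int_0^T\Big|\E_s\sum_ir_iX_i\Big|\,ds\lesssim\ell^{3/2}\Big(\E_\mu\Theta+\sup_{s\le T}\E_s\Theta\Big)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\E_sLg=\ell\frac d{ds}\E_sg$. Integrate by parts and use \eqref{moments}.

(2) Write $F=-Lg+r$ by Corollary \ref{hypo}, and apply (1) to $g$. Apply \eqref{CS} to $h=S_b^{-1}r$. Here \eqref{moments}, used for each $\partial_{b_k}h$, gives $\E_s\Gamma_b(h)\lesssim\ell^{2n+2}\|r\|_*^2$.

(3) Let $h=\sum_iX_iS_b^{-1}r_i$, so that $S_bh=\sum_ir_iX_i$. The $r_i$ have no monomial in common. Hence $\Theta$ is the conditional expectation of $\Gamma_b(h)$ under $\mu$, given the modes of frequency at most $R$. Every monomial of $\Gamma_b(h)-\Theta$ therefore has a factor of frequency above $R$. By Lemma \ref{hyper},
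\[
\|\Gamma_b(h)-\Theta\|_{-1}\le R^{-1}\|\Gamma_b(h)\|\lesssim R^{-1}\E_\mu\Gamma_b(h)=R^{-1}\E_\mu\Theta .
\]
As $R$ exceeds every power of $\ell$, part (2) gives $\int_0^T\E_s\Gamma_b(h)\,ds\le\int_0^T\E_s\Theta\,ds+\E_\mu\Theta$ for large $N$. We conclude by \eqref{CS}.
\end{proof}

We write $F\approx F'$ if, for every $\theta\in C^1([0,T])$,
\[
\sup_{t\le T}\Big|\int_0^t\theta(s)\,\E_s(F-F')\,ds\Big|=o(\ell^2).
\]
Let $K_0=\ell^{3/4}$ and $J_a^0(y)=J_a(\Pi_{K_0}y)$.

\begin{proposition}\label{replace}
For every fixed $p$,
\[
G_p\approx\nu_*\ell|p|^2u_p,\qquad J_{p,u}\approx J_{p,u}^0-\nu_*\ell|p|^2u_p,\qquad J_{p,b}\approx J_{p,b}^0 .
\]
\end{proposition}

\begin{proof}
\emph{Frequencies above $K^2$.} In \eqref{FD} we have $L\phi_p\approx0$ and $Lg^{(i)}\approx0$ by Lemma \ref{noneq} (1), and $P_Kr^{(i)}\approx0$ by Lemma \ref{noneq} (2). Lemma \ref{noneq} (3), with a single index, $X=1$ and $R=K$, bounds the contribution of $(1-P_K)r^{(i)}$ by $O(\ell^{3/2}\log\ell)$. Hence $D_p\approx0$ and $G_p\approx\lambda_pu_p$. By Lemma \ref{entropy} (2) and \eqref{production}, $|\E_su_p|\lesssim\ell$. So \eqref{phi} gives the first assertion.

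\emph{Intermediate magnetic frequencies.} It remains to treat $J_p^<-J_{p,u}^0$, whose frequencies lie in $(K_0/2,2K^2]$. Let
\[
\cW=\sum_{K_0/2<|k_a|\le2K^2}\frac{|y_a|^2}{|k_a|^2}.
\]
By Lemma \ref{entropy} (1) and \eqref{production},
\begin{equation}\label{W}
\E_\mu\cW+\sup_{s\le T}\E_s\cW\lesssim\ell^2K_0^{-2}+\log K\lesssim\sqrt\ell .
\end{equation}
The part of $J_p^<-J_{p,u}^0$ that is quadratic in $b$ equals $S_bh$, where $h$ is quadratic with coefficients $O(|k|^{-2})$. Thus $\Gamma_b(h)\lesssim\cW$ pointwise. By \eqref{CS} this part contributes $O(\ell^{7/4})$.

\emph{Intermediate velocity frequencies.} The part that is quadratic in $u$ is $F=\sum_qu_q\dm X_q$, where $X_q$ is $\alpha(p;q,p-q)u_{p-q}$ or zero. Apply Proposition \ref{screen} with $\rho_q=N$ and $\delta=2K^2/N$. Then $Z^2\lesssim\sqrt\ell$. By \eqref{screen1}, \eqref{screen2} and Lemma \ref{noneq} (1), (2), we have $F\approx\sum_qr_q\dm X_q$.

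Let $R=\sqrt N$. Every monomial of $P_Rr_q=P_RA_+\chi_q$ has a $b$-factor of frequency above $N/16$. By Lemma \ref{basic} (3), $\|P_Rr_q\|_*\lesssim(\ell/N)^{1/2}|q|^{-1}$. By \eqref{array},
\[
\Big\|\sum_q(P_Rr_q)\dm X_q\Big\|_*\lesssim(\ell/N)^{1/2}Z,
\]
and this sum is $\approx0$ by Lemma \ref{noneq} (2). The polynomials $(1-P_R)r_q$ and $X_q$ are independent under $\mu$, so their Wick product is their ordinary product. Lemma \ref{noneq} (3) applies, with $\Theta\lesssim\sum_q|q|^{-2}|X_q|^2\lesssim\cW$. By \eqref{W} the contribution is again $O(\ell^{7/4})$. In view of \eqref{split}, the second assertion is proved.

\emph{The induction equation.} We have $J_{p,b}-J_{p,b}^0=S_bh$ with $h=\sum\beta(p;q,j)|j|^{-2}u_qb_j$, where only $|q|,|j|>K_0/2$ occur. By \eqref{vertex}, $\Gamma_b(h)\lesssim\sum_{|q|>K_0/2}|q|^{-4}|u_q|^2$. Lemma \ref{entropy} (1) gives $\E_s\Gamma_b(h)\lesssim1$, and \eqref{CS} gives the third assertion.
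\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm2}}

Here $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\T^2)$. Let $\cQ$ be the symmetric bilinear map for which $\cQ(y,y)$ is the nonlinearity of \eqref{approx} with $\Pi_N$ replaced by the Leray projection. For smooth divergence-free pairs $\langle y,\cQ(y,y)\rangle=0$. Polarization and integration by parts give
\begin{equation}\label{trilinear}
\big|\langle w,\cQ(Y,Y)\rangle+\langle Y,\cQ(w,w)\rangle\big|=\big|\langle w,\cQ(Y-w,Y-w)\rangle\big|\lesssim\|\nabla w\|_{L^\infty}\|Y-w\|_{L^2}^2 .
\end{equation}

Fix $M$ and let $w=(v^M,B^M)=\Pi_M\bar y$. Then $w$ is $C^1$ in time, $\|\nabla w\|_{L^\infty}$ is bounded uniformly in $M$, and
\begin{equation}\label{weq}
\partial_tw=\cQ(w,w)+\nu_*(\Delta v^M,0)+\mathcal E,\qquad\mathcal E=\Pi_M\cQ(\bar y,\bar y)-\cQ(w,w).
\end{equation}
Since $\bar y\in C([0,T];H^3)$, we have $\varepsilon_M:=\sup_{t\le T}(\|\mathcal E\|_{L^2}^2+\|\bar y-w\|_{L^2}^2)\to0$ as $M\to\infty$. For $N$ so large that $K_0\ge M$, put
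\[
Y=\ell^{-1}\Pi_{K_0}y,\qquad\bar m(t)=(\bar m_u,\bar m_b)(t)=\E_tY,
\]
and
\begin{equation}\label{hM}
\mathcal H_M(t)=\ell^{-2}H(f_t\mu\,|\,\mu^{\ell w(t)})=\ell^{-2}H(f_t)-\langle\bar m,w\rangle+\tfrac12\|w\|_{L^2}^2 .
\end{equation}
We compute the increments of the three terms on the right. Below, $o(1)$ refers to $N\to\infty$ at fixed $M$, uniformly in $t\le T$.

For the first term, test the definition of $I(f_s)$ with the real polynomial $h_s=-\ell\sum_{|p|\le M}\overline{v_p(s)}\,\phi_p$. We have $\eta S_bh_s=\ell\sum_{|p|\le M}\overline{v_p(s)}G_p$. By \eqref{phi}, \eqref{phibounds} and \eqref{moments},
\[
\eta\,\E_s\Gamma_b(h_s)=\ell^3\big(\nu_*\|\nabla v^M\|_{L^2}^2+o(1)\big).
\]
Thus \eqref{production} and the first assertion of Proposition \ref{replace} give
\begin{equation}\label{inc1}
\ell^{-2}\big(H(f_t)-H(f_0)\big)\le-\nu_*\int_0^t\big(2\langle\nabla\bar m_u,\nabla v^M\rangle-\|\nabla v^M\|_{L^2}^2\big)\,ds+o(1).
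\end{equation}

For the second term, $\frac d{ds}\bar m_a=\ell^{-2}\E_sLy_a$ for $|k_a|\le M$. The linear part of $L$ contributes $O(1/\ell)$. By Proposition \ref{replace} and \eqref{weq},
\begin{multline}\label{inc2}
\langle\bar m,w\rangle\Big|_0^t=\int_0^t\E_s\big[\langle w,\cQ(Y,Y)\rangle+\langle Y,\cQ(w,w)\rangle\big]\,ds\\
+\int_0^t\big(\langle\bar m,\mathcal E\rangle-2\nu_*\langle\nabla\bar m_u,\nabla v^M\rangle\big)\,ds+o(1).
\end{multline}
For the third term, \eqref{weq} gives
\begin{equation}\label{inc3}
\tfrac12\|w\|_{L^2}^2\Big|_0^t=\int_0^t\big(\langle w,\mathcal E\rangle-\nu_*\|\nabla v^M\|_{L^2}^2\big)\,ds .
\end{equation}

Insert \eqref{inc1}--\eqref{inc3} into \eqref{hM}. All terms containing $\nu_*$ cancel. By \eqref{trilinear} and $\mathcal H_M(0)\le\varepsilon_M$,
\[
\mathcal H_M(t)\le C\varepsilon_M+C\int_0^t\E_s\|Y-w\|_{L^2}^2\,ds+o(1),
\]
with $C$ independent of $M$ and $N$. Lemma \ref{entropy} (1), translated by $\ell w$, gives
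\[
\E_s\|Y-w\|_{L^2}^2\le4\mathcal H_M(s)+CK_0^2\ell^{-2}=4\mathcal H_M(s)+o(1).
\]
By Gronwall's inequality, $\limsup_N\sup_{t\le T}\mathcal H_M(t)\le C\varepsilon_M$.

By Lemma \ref{entropy} (2) and \eqref{production}, $\|\E_ty\|_{L^2}\lesssim\ell$. Hence replacing $w$ by $\Pi_N\bar y$ changes the normalized relative entropy by $O(\varepsilon_M^{1/2})$. Letting $M\to\infty$ proves \eqref{entropyconv}. The convergence in $H^{-\sigma}$ follows from Lemma \ref{entropy} (1), translated by $\ell\Pi_N\bar y(t)$, with the summable weights $|k_a|^{-2\sigma}$. \qed

\subsection{Proof of Theorem \ref{thm3}}

We keep the notation $u_k,b_k$ for the horizontal coordinates. Let $u_k^{\rm v},b_k^{\rm v}$ be the coordinates of the vertical components in the basis $e^{ik\cdot x}/2\pi$, and include them in $S_u,\Gamma_u$ and $S_b,\Gamma_b$ respectively.

The nonlinear terms still preserve the energy. They also preserve the Lebesgue measure, since $J_a$ does not depend on $y_a$. Because $\nabla\times((\nabla\times b)\times b)=\nabla\times\operatorname{div}(b\otimes b)$, the Hall coefficients are $O(|\iota_N||k_a|^2)$, so $|V|\lesssim|k_a|$ remains true. The horizontal momentum equation is unchanged. The horizontal magnetic field is transported by $u-\iota_N\nabla\times b$. That is, in $J_{p,b}$ the coordinate $u_q$ is replaced by
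\[
u_q^{\rm e}=u_q+\iota_N|q|b_q^{\rm v},\qquad|\iota_N||q|\lesssim1 .
\]
Hence Lemma \ref{basic} holds. Moreover \eqref{Aplus}, \eqref{return} and Proposition \ref{screen} hold, by the same proofs, with $u_q^{\rm e}$ in place of $u_q$. We also have
\begin{equation}\label{hall}
\Big\|\sum_q(u_q^{\rm e}-u_q)\dm X_q\Big\|_*^2\lesssim N^{-2}\sum_q\|X_q\|^2\lesssim Z^2,
\end{equation}
because $|q|^2(1+\log(N/|q|))\lesssim N^2$. So \eqref{screen1} holds for $u_q$ as well, and Corollary \ref{hypo} holds for all $F$ that do not depend on $u^{\rm v}$. It is applied only to such $F$, since $L$ maps pol\-y\-no\-mi\-als in the horizontal fields to polynomials without $u^{\rm v}$.

In Proposition \ref{stress} we treat $F_2$ by the version of Proposition \ref{screen} with $u^{\rm e}$. The remaining changes are three additional terms.
\begin{itemize}
\item The remainder $r^{(1)}$ acquires $\lambda_p(u_p-u_p^{\rm e})$, whose $*$-norm is $O(\ell/N)$.
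\item In the only use of \eqref{screen2}, in Proposition \ref{replace}, the sum in \eqref{hall} has $*$-norm $O(K^2/N)$.
\item By \eqref{vertex}, the Hall part of $J_{p,b}$ has $*$-norm $O(\sqrt\ell/N)$.
\end{itemize}
These are negligible by Lemma \ref{ito} and Lemma \ref{noneq} (2). Finally, \eqref{inc1}--\eqref{inc3} use only the equations of the horizontal modes, because $w$ is horizontal. We take for $Y$ the horizontal part of $\ell^{-1}\Pi_{K_0}y$ and conclude as before. \qed

\section{Appendix}

\subsection{Preliminaries}

\begin{lemma}[Gaussian hypercontractivity, {\cite[Chapters 3 and 5]{J97}}]\label{hyper}
For a polynomial $F$ of degree at most $n$ and $m\ge2$, we have $\|F\|_{L^m(\mu)}\le C_nm^{n/2}\|F\|$ and $\|F\|\le C_n\|F\|_{L^1(\mu)}$.
\end{lemma}

The first bound of the next lemma is the usual forward-backward martingale estimate, as in \cite{GJ13}.

\begin{lemma}\label{ito}
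Let $y$ be the stationary solution, $\tau\le T$, and $g,r$ polynomials of degree at most $n$. Let $\mathcal M^g_t=g(y(t))-g(y(0))-\int_0^tLg(y(s))\,ds$. Then
\begin{gather*}
\E\sup_{t\le\tau}\Big|\int_0^tr(y(s))\,ds\Big|^2\lesssim\tau\|r\|_*^2,\qquad\E\sup_{t\le\tau}|\mathcal M^g_t|^2\lesssim\tau\|g\|_1^2,\\
\E\sup_{t\le T}|g(y(t))|^2\lesssim\ell^{n+1}\|g\|^2 .
\end{gather*}
\end{lemma}

\begin{proof}
The bracket of $\mathcal M^g$ is $2\int(\nu\Gamma_u+\eta\Gamma_b)(g)\,ds$, and Doob's inequality gives the second bound.

For the first, let $h=(\nu S_u+\eta S_b)^{-1}r$. Then $\E_\mu(\nu\Gamma_u+\eta\Gamma_b)(h)\le\eta^{-1}\|r\|_*^2$. The reversed process $y(\tau-\cdot)$ has generator $-\nu S_u-\eta S_b-A$. If $\widehat{\mathcal M}^h$ is the corresponding martingale, then
\[
2\int_0^tr(y(s))\,ds=\mathcal M^h_t+\widehat{\mathcal M}^h_\tau-\widehat{\mathcal M}^h_{\tau-t},
\]
and Doob's inequality applies again.

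For the third, we have $\|Lg\|\lesssim N^2\|g\|$ and $\|g\|_1\lesssim N\|g\|$. Use Lemma \ref{hyper} and the Burkholder-Davis-Gundy inequality, whose constant in $L^m$ is $O(\sqrt m)$. They show that the supremum of $|g(y(t))|$ over an interval of length $N^{-4}$ has $L^m$-norm $O(m^{(n+1)/2}\|g\|)$. Sum the $m$-th powers over $O(N^4)$ intervals and take $m=\ell$.
\end{proof}

\begin{lemma}\label{entropy}
Let $f$ be a probability density with respect to $\mu$.
\begin{enumerate}
\item If $0\le\omega_a\le\omega$, then $\int\sum_a\omega_a|y_a|^2f\,d\mu\le4\omega H(f)+2\sum_a\omega_a$.
\item $\|\int yf\,d\mu\|_{L^2}^2\le2H(f)$.
\item The inequality \eqref{production} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $\int\Phi f\,d\mu\le H(f)+\log\E_\mu e^\Phi$. For (1) take $\Phi=\sum_a\omega_a|y_a|^2/(4\omega)$, and note that $-\log(1-x)\le2x$ on $[0,1/2]$. For (2) take $\Phi$ linear.

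For (3), let first $\nu>0$. Then \eqref{approx} is a nondegenerate finite-dimensional diffusion with polynomial drift and finite moments. Its entropy decreases at the classical rate $\int(\nu\Gamma_u(f)+\eta\Gamma_b(f))f^{-1}d\mu$, and the time change contributes the factor $1/\ell$. For a real polynomial $h$,
\[
\int(2S_bh-\Gamma_b(h))f\,d\mu=\int(2\Gamma_b(h,f)-f\Gamma_b(h))\,d\mu\le\int\Gamma_b(f)f^{-1}d\mu,
\]
which proves \eqref{production}. Now let $\nu\searrow0$ at fixed $N$. The solutions converge in law together with all their moments. Both $H$ and $I$ are lower semicontinuous under such convergence, so Fatou's lemma gives the case $\nu=0$.
\end{proof}

\subsection{Detailed computations}\label{details}

For $p=k+k'$,
\[
\int_{\T^2}\overline{e_p}\cdot(e_k\cdot\nabla)e_{k'}\,dx=-\frac{(k^\perp\cdot k')(p\cdot k')}{2\pi|p||k||k'|}.
\]
This is at most $|p|/2\pi$ in modulus, because $k^\perp\cdot k'=k^\perp\cdot p$. Its symmetric and antisymmetric parts give \eqref{J} with
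\[
\alpha(p;k,k')=\frac{(k^\perp\cdot k')(|k'|^2-|k|^2)}{4\pi|p||k||k'|},\qquad\beta(p;q,j)=\frac{(q^\perp\cdot j)|p|}{2\pi|q||j|}.
\]
Since $|q^\perp\cdot j|\le\min\{|q||j|,|p||j|,|p||q|\}$, the bounds \eqref{vertex} follow.

\begin{lemma}\label{lattice}
The following hold for large $N$.
\begin{enumerate}
\item If $|q|\le\rho\le N$ and $R=\sqrt{N\rho}/16$, then $\gamma_q^R\gtrsim|q|^2(1+\log(N/\rho))$, uniformly in $q$ and $\rho$.
\item For fixed $p$, $\gamma_p^{K^2}=\frac{|p|^2}{16\pi}\log(N/K^2)+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the case of equality in \eqref{array},
\[
\gamma_q^R=2\sum_{k+k'=q,\ |k|,|k'|>R}\frac{\alpha(q;k,k')^2}{|k|^2+|k'|^2}.
\]
Write $k=q/2+z$ and $k'=q/2-z$, and let $\vartheta$ be the angle between $q$ and $z$. Then
\[
|\alpha(q;k,k')|=\frac{|q||z|^2|\sin2\vartheta|}{4\pi|k||k'|}.
\]

For (1), keep the points $z\in q/2+\mathbb Z^2$ with $4R<|z|\le N/2$ and $|\sin2\vartheta|\ge1/2$. For these, $|\sin\vartheta|\ge1/4$ and $|q|<4|z|$. Hence
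\[
R<|z|/4\le|k|,|k'|\le\min\{3|z|,N\},
\]
and $\gamma_q^R\gtrsim|q|^2\sum_z|z|^{-2}$. The sectors have a fixed opening, inner radius at least $\sqrt N/4$, and ratio of radii $2\sqrt{N/\rho}$. This gives (1).

For (2), the summand including the factor two is
\[
\frac{|p|^2\sin^22\vartheta}{16\pi^2|z|^2}+O(|z|^{-3}).
\]
Replacing the sum by the integral over $K^2<|z|<N$ costs $O(1)$, and $\int_0^{2\pi}\sin^22\vartheta\,d\vartheta=\pi$.
\end{proof}

\subsection{Table of essential notations}\mbox{}

\begin{center}
\begin{tabular}{ll}
\hline
Symbols&Meaning or location\\
\hline
$\ell$, $K$, $K_0$&$\log N$, $\exp(\sqrt\ell)$, $\ell^{3/4}$\\
$\nu_*$&$1/(16\pi\eta)$\\
$J_a$, $\alpha$, $\beta$&\eqref{J}\\
$\|\cdot\|_1$, $\|\cdot\|_{-1}$, $\|\cdot\|_*$&\eqref{norms}\\
$P_R$&before Lemma \ref{basic}\\
$G_q^R$, $\gamma_q^R$&\eqref{G}\\
$\chi_q$, $r_q$, $Z$&Proposition \ref{screen}\\
$G_p$, $D_p$, $\phi_p$, $\lambda_p$&\eqref{split}, \eqref{phi}\\
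$\approx$, $J_a^0$&before Proposition \ref{replace}\\
\hline
\end{tabular}
\end{center}

\end{document}
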